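\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bH}{\overline H}
\newcommand{\rig}{{\rm rig}}
\newcommand{\dia}{\diamondsuit}

\begin{document}

\title{Tubular neighborhoods and the ramification of direct image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a regular scheme $X$ over a complete discrete valuation ring,
embedded in a smooth scheme, we prove that the part of the \'etale
cohomology $H^q$ of the geometric generic fiber fixed by the
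ramification group $G^r$ is the cohomology of the tube of radius
$|\pi|^r$ around $X$. The ring may have mixed characteristic and
imperfect residue field, and the closed fiber of $X$ is arbitrary.
In relative dimension $0$ and degree $0$, the statement is the
definition of $G^r$ by Abbes and Saito. In general, it computes all
the slopes and the conductor of each $H^q$ separately. We also extend
Deligne's theory of close local fields to regular schemes of any
dimension.
\end{abstract}

Let $K$ be a complete discrete valuation field with uniformizer $\pi$
and residue field $k$ of characteristic $p>0$. We allow $K$ to have
characteristic $0$ or $p$, and $k$ to be imperfect. Let $C$ be the
completion of an algebraic closure $\bar K$, and let $(G^r)$ be the
filtration of the absolute Galois group $G$ defined in \cite{AS}. If
$k$ is perfect, then $G^{r+1}$ is the classical ramification group
with upper index $r$. Let $\Lambda$ be a finite ring of order prime
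to $p$.

Let $X$ be a regular proper scheme over $\cO_K$, embedded in a smooth
scheme $P$. For a rational number $r>1$, let $X^r$ be the rigid
analytic neighborhood of the generic fiber of $X$ defined by
$|f|\leqq|\pi|^r$ for the local equations $f$ of $X$ in $P$. We prove
in Theorem \ref{thmtube} that restriction defines an isomorphism
\begin{equation*}
H^q(X^r_C,\Lambda)\longrightarrow H^q(X_{\bar K},\Lambda)^{G^r}
\tag{\ref{eqmain}}
\end{equation*}
for every $q$. Thus a cohomology class is fixed by $G^r$ if and only
if it extends to the tube of radius $|\pi|^r$, the extension is
unique, and the tube carries no other classes. The theorem does not
require properness, and so it also describes the ramification
filtration on the nearby cycles.

Assume for a moment that $k$ is perfect and that $\Lambda$ is a field.
Then (\ref{eqmain}) gives the formula
\begin{equation*}
{\rm Sw}\,H^q(X_{\bar K},\Lambda)=
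\int_1^\infty\bigl(\dim H^q(X_{\bar K},\Lambda)
-\dim H^q(X^r_C,\Lambda)\bigr)\,dr
\tag{\ref{eqsw}}
\end{equation*}
for the Swan conductor in each degree, Corollary \ref{corcond}. The
conductors of the individual groups $H^q$ are the ones that occur in
the conjectural functional equations of Serre \cite{Se}. The formula
conjectured by Bloch \cite{Bl} concerns their alternating sum. Kato
and Saito proved it when the reduced closed fiber has normal crossings
\cite{KS}. Saito proved the geometric projective case, together with a
push-forward formula for characteristic cycles, in \cite{Sa}, which is
our starting point; see \cite{SXY} for proper morphisms. Beraldo and
Pippi proved it for hypersurfaces in mixed characteristic \cite{BP}.
These formulas compute one integer, which is a sum over all the
degrees and all the slopes. The isomorphism (\ref{eqmain}) separates
both. Since $k$ may be imperfect, it applies to each direct image
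$R^qf_*\Lambda$ along each divisor of a base of any dimension. We do
not prove Bloch's formula in mixed characteristic, nor the
independence of $\ell$ of the conductors. By (\ref{eqsw}), Bloch's
formula and the independence of $\ell$ of the Swan conductors become
statements on Betti numbers of tubes, in which no Galois action
appears.

For $X=\Spec\cO_L$ and $q=0$, the isomorphism (\ref{eqmain}) is the
definition of $G^r$, and we use this case in the proof. For the same
$X$ and $q>0$, it says that the affinoids of Abbes and Saito have no
higher cohomology, Corollary \ref{corAS}. In higher dimension, the
earlier results known to us concern sufficiently small radii or
sufficiently high congruences. Huber \cite{Hu2} and Ito \cite{It}
compare the cohomology of a variety with that of its small tubes, and
Berkovich \cite{Be} and Kisin \cite{Ki} prove continuity theorems for
vanishing cycles and for Galois representations. The point of
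(\ref{eqmain}) is that it holds for every $r>1$.

The tube $X^r$ depends only on the reduction of $X$ modulo $\pi^m$ for
$m\geqq r$. We show in Theorem \ref{thmclose} that even the field may
be changed: the representation $H^q(X_{\bar K},\Lambda)^{G^m}$ of
$G/G^m$ is determined by the scheme $X\otimes\cO_K/\pi^m$ over the
ring $\cO_K/\pi^m$, for every $m\geqq2$. In relative dimension $0$,
this is the theory of close local fields of Deligne \cite{De},
extended to imperfect residue fields in \cite{Ha}, \cite{HT}. For
$m=2$, it shows that the Euler factor of each $H^q$ depends only on a
regular model modulo $\pi^2$. For semi-stable models, this follows
from the work of Nakayama \cite{Na}.

In equal characteristic, ramification groups can be studied on a
neighborhood of the diagonal in the self-product of the base
\cite{Sa2}. Microlocal methods in mixed characteristic, such as
\cite{OT}, work without this product. We use the product
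$\Spd K\times\Spd K$ of diamonds \cite{Sch}, \cite{SW}, in which the
neighborhood $\cR$ of radius $|\pi|^r$ of the diagonal makes sense.
For $K={\mathbf Q}_p$, its fibers are the discs for the distance
between untilts studied in \cite{FF}.

The main step is Proposition \ref{prlift}. It says that the liftings
of a truncated point of a {\em regular} scheme form an acyclic space,
provided that the untilt is allowed to move together with the point.
We show that this space is a ball with a varying untilt, and that it
becomes an ordinary perfectoid ball after a tower of coverings of
degree $p$. Applying this to $X$ and to $P$, we compute the cohomology
of $X^r$ in two ways by the functor $T$ that $\cR$ defines on Galois
modules. The comparison of the two computations gives (\ref{eqmain}).

Applied to $P$ alone, the argument shows that $G^r$ acts trivially on
the cohomology of $X^r$ for an arbitrary closed subscheme $X$. We
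deduce in Proposition \ref{prbound} a sharp bound for the slopes in
terms of differentials. It is an analogue in all dimensions of the
bound of Fontaine for finite flat algebras \cite{Fo}.

\tableofcontents

\section{Liftings and acyclicity}

\subsection{Preliminaries on tubes and ramification groups}\label{sstube}

We keep the notation $K,\pi,k,C,G$ and $\Lambda$ of the introduction,
and we assume $\Lambda\neq0$. The valuation $v$ of $C$ is normalized
by $v(\pi)=1$. Schemes over $\cO_K$ denoted by $X,Y,P$ are separated
and of finite type. We put $X_m=X\otimes\cO_K/\pi^m$. The letter $r$
always denotes a rational number $r>1$.

For a scheme $Y$ over $\cO_K$, let $Y^\rig$ be the generic fiber of
its $\pi$-adic completion, regarded as an adic space over
$\Spa(K,\cO_K)$.

\begin{df}
Let $X\subset Y$ be a closed subscheme. The {\em tube}
$X^r_Y\subset Y^\rig$ is the quasi-compact open subspace defined, on
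each affine open subscheme of $Y$, by $|f_i|\leqq|\pi|^r$ for
generators $f_i$ of the ideal of $X$.
\end{df}

We have $X^r_X=X^\rig$, and $X^r_Y=(X_m)^r_Y$ for $m\geqq r$. For a
quasi-compact separated rigid space $U$ over $K$, we write
$$\bH^q(U)=H^q(U_C,\Lambda).$$
This is a discrete $G$-module. We have
$\bH^q(X^\rig)=H^q(X_{\bar k},R\Psi\Lambda)$, and this equals
$H^q(X_{\bar K},\Lambda)$ if $X$ is proper
\cite[Sections 3.5 and 3.7]{Hu}. In particular, a closed ball over $C$
has the cohomology of a point.

We use the following properties of the closed normal subgroup
$G^r\subset G$, proved in
\cite[Theorem 3.3, Remark 3.5, Proposition 3.7]{AS}.

\smallskip
(R1) The group $G^r$ is contained in the wild inertia group. Hence it
is a pro-$p$ group.

(R2) Let $L$ be a finite separable extension of $K$ and embed
$X=\Spec\cO_L$ in an affine space $P$. Then the map
$X(C)\to\pi_0(X^r_{P,C})$ induces a bijection
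$X(C)/G^r\to\pi_0(X^r_{P,C})$.
\smallskip

Let $D^+(G,\Lambda)$ be the bounded below derived category of discrete
$\Lambda[G]$-modules. By (R1), the category of discrete
$\Lambda[G]$-modules is the product of two subcategories: the modules
on which $G^r$ acts trivially, and the modules without non-zero
$G^r$-invariants. Hence every $N\in D^+(G,\Lambda)$ has a functorial
decomposition
\begin{equation}
N=N^{G^r}\oplus N^-,\qquad H^q(N^{G^r})=H^q(N)^{G^r}.
\label{eqdec}
\end{equation}

\subsection{Acyclic morphisms}\label{ssac}

We use the theory of diamonds and of small v-sheaves \cite{Sch}. By a
{\em test object} we mean a strictly totally disconnected perfectoid
space $S=\Spa(R,R^+)$ of characteristic $p$. Every \'etale covering of
$S$ splits. In particular, every open covering is refined by a finite
partition into open and closed subsets. The test objects form a basis
of the v-topology \cite[Section 7]{Sch}, and we describe v-sheaves by
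their values on them.

We call $\xi\in W(R^+)$ {\em primitive} if it is a unit multiple of
$p+[\varpi]a$ for a pseudo-uniformizer $\varpi\in R^+$ and
$a\in W(R^+)$. The untilts $(R^\sharp,R^{\sharp+})$ of $S$ correspond
to the ideals generated by primitive elements, by
$R^{\sharp+}=W(R^+)/(\xi)$ \cite[Theorem 6.2.11]{SW}. The case $\xi=p$
is included. We write $a^\sharp\in R^{\sharp+}$ for the image of $[a]$.
For a pseudo-uniformizer $\varpi$, the element $\varpi^\sharp$ is a
non-zero divisor and $R^{\sharp+}$ is $\varpi^\sharp$-adically
complete. The ring $W(R^+)$ is complete for the ideal
$(\xi,[\varpi])$, which defines the same topology as $(p,[\varpi])$.

For a point $z\in S$, let $\kappa(z)$ be the residue field of the
valuation ring of $z$. It is perfect. The homomorphism
\begin{equation}
W(R^+)\to W(\kappa(z))
\label{eqWz}
\end{equation}
sends $[\varpi]$ to $0$ and a primitive element to a unit multiple of
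$p$. An element of $W(R^+)$ is a unit if its image is a unit for every
$z$. Hence, if one primitive element divides another, they generate
the same ideal. Note also that $\xi+[\varpi]a$ is primitive if $\xi$
is.

Cohomology and direct images are taken for the v-topology. For a rigid
space $U$ and its diamond $U^\dia$, this gives the \'etale cohomology
of $U$ \cite[Propositions 14.7, 14.8, Lemma 15.6]{Sch}. We identify
$D^+(G,\Lambda)$ with the category of bounded below \'etale complexes
on $\Spd K=\Spa(K,\cO_K)^\dia$. We need two further results.

\smallskip
(D1) If $f$ is a quasi-compact and quasi-separated morphism of small
v-sheaves, then $Rf_*$ preserves bounded below \'etale complexes of
$\Lambda$-modules and commutes with every base change
\cite[Proposition 17.6]{Sch}.

(D2) A cofiltered limit of spatial diamonds is a spatial diamond, and
its cohomology with constant coefficients is the colimit of the
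cohomology groups \cite[Lemma 11.22, Proposition 14.9]{Sch}.

\begin{df}
A morphism $f\colon Z\to Z'$ of small v-sheaves is {\em acyclic} if it
is quasi-compact, quasi-separated and surjective, and if $M\to Rf_*M$
is an isomorphism for every $\Lambda$-module $M$.
\end{df}

This property is stable under base change and is v-local on $Z'$; see
\cite[Proposition 10.11]{Sch} for the finiteness conditions.

\begin{lm}\label{lmac}
{\rm 1.} Let $f\colon Z\to Z'$ be acyclic and let ${\mathcal F}$ be
the pull-back of an object of $D^+(G,\Lambda)$ by a morphism
$Z'\to\Spd K$. Then ${\mathcal F}\to Rf_*f^*{\mathcal F}$ is an
isomorphism.

{\rm 2.} Let $S$ be a test object. A closed unit ball of finite
dimension over an untilt of $S$ over $K$ is acyclic over $S$. For any
set $I$, the perfectoid ball $\Spa(R_1,R_1^+)\mapsto(R_1^+)^I$ over
$S$ is acyclic.
\end{lm}

\begin{proof}
1. We may replace $Z'$ by its v-covering $Z'\times_{\Spd K}\Spd C$.
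Then the cohomology sheaves of ${\mathcal F}$ are constant.

2. In finite dimension, these are base changes of rigid balls over $K$
and over ${\mathbf F}_p((t))$, and (D1) applies. For infinite $I$, we
pass to the limit by (D2).
\end{proof}

\subsection{Twisted balls}\label{ssball}

In this subsection and the next, we fix a test object $S=\Spa(R,R^+)$,
a primitive element $\xi$ and a pseudo-uniformizer $\varpi\in R^+$. We
put
$$A=W(R^+),\qquad J=(\xi,[\varpi])\subset A.$$
For a possibly infinite family of variables $w=(w_i)_{i\in I}$, let
$A\langle w\rangle$ be the $J$-adic completion of $A[w]$. Let
$S_1=\Spa(R_1,R_1^+)$ be a test object over $S$ and let $R_1^\sharp$
be {\em any} untilt of $S_1$. Then $R_1^{\sharp+}$ is an $A$-algebra,
and elements of $A\langle w\rangle$ can be evaluated on
$(R_1^{\sharp+})^I$.

\begin{df}
Let $\eta\in A\langle w\rangle$ be congruent to $\xi$ modulo
$[\varpi]$. The {\em twisted ball} $B_\eta$ is the v-sheaf over $S$
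whose $S_1$-points are the pairs consisting of an untilt $R_1^\sharp$
and of $w\in(R_1^{\sharp+})^I$ such that $\eta(w)=0$.
\end{df}

Consider such a pair, write $R_1^{\sharp+}=W(R_1^+)/(\xi_1)$, and lift
$w$ to $\tilde w\in W(R_1^+)^I$. The element $\eta(\tilde w)$ is
primitive and is divisible by $\xi_1$. Hence we have
\begin{equation}
(\xi_1)=(\eta(\tilde w)),\qquad (\xi_1,[\varpi])=JW(R_1^+).
\label{eqxi}
\end{equation}

\begin{pr}\label{prball}
The morphism $B_\eta\to S$ is acyclic.
\end{pr}

\begin{proof}
We first check that $B_\eta$ is a spatial diamond. By (\ref{eqxi}), it
lies over the locus $|\xi|\leqq|[\varpi]|$ in
$S\times\Spd{\mathbf Z}_p$. This locus is the diamond of a rational
subset $D$ of $\Spa(A,A)$ on which $[\varpi]$ is invertible
\cite[Proposition 11.2.1]{SW}. Choose polynomials $\eta^{(n)}\in A[w]$
congruent to $\eta$ modulo $J^n$. Then $B_\eta$ is a cofiltered limit
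of the diamonds of the rational subsets
$|\eta^{(n)}|\leqq|[\varpi]|^n$ of balls of finite dimension over $D$.
These are spatial \cite[Section 15]{Sch}, and so is $B_\eta$ by (D2).
In particular, $B_\eta\to S$ is quasi-compact and quasi-separated. It
has the section given by $w=0$ and $\xi_1=\eta(0)$.

For $\nu\in{\mathbf N}^{(I)}$, put
$\eta_\nu(w)=\eta((w_i^{p^{\nu_i}})_i)$. The twisted balls
$B_{\eta_\nu}$ form a projective system; let $\widetilde B$ be its
limit. An $S_1$-point of $\widetilde B$ is a point of $B_\eta$
together with compatible $p$-power roots of the $w_i$. In other words,
it is an untilt together with $w^\flat\in(R_1^+)^I$ such that
$\eta((w^\flat)^\sharp)=0$. By (\ref{eqxi}), every $w^\flat$ occurs
for exactly one untilt, the one defined by $\eta([w^\flat])$.
Therefore $\widetilde B$ is the perfectoid ball over $S$. By Lemma
\ref{lmac}.2, the composition
\begin{equation}
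H^q(S,M)\to H^q(B_\eta,M)\to
H^q(\widetilde B,M)=\varinjlim_\nu H^q(B_{\eta_\nu},M)
\label{eqcomp}
\end{equation}
is an isomorphism for every $\Lambda$-module $M$.

We show that the second arrow is injective. A transition morphism is a
composition of morphisms $g\colon B'\to B$ of twisted balls which
extract a $p$-th root of one coordinate $w$. It is enough to show that
$M\to Rg_*M$ has a retraction. The fiber of $g$ over a geometric point
$\Spa(C_1,C_1^+)$ is a disjoint union of copies of this point, indexed
by the distinct roots of $T^p-w$. Hence $R^qg_*M=0$ for $q>0$ by (D1).
Let $B''\to B$ be the sheaf of factorizations
$T^p-w=\prod_{i=1}^p(T-z_i)$. It is a closed subsheaf of a ball over
$B$, and every geometric point of $B$ lifts to it. Thus it is a
v-covering \cite[Lemma 12.11]{Sch}. On $B''$, the sections $z_i$ of
$g$ define a morphism $\sum_iz_i^*\colon g_*M\to M$. Its stalks do not
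depend on the order of the $z_i$, so it descends to $B$. Its
composition with $M\to g_*M$ is the multiplication by $p$, which is
invertible in $\Lambda$.

Consequently the first arrow in (\ref{eqcomp}) is an isomorphism. The
base change of $B_\eta$ to a test object over $S$ is again a twisted
ball, and the assertion follows.
\end{proof}

\subsection{Regularity and liftings}\label{sslift}

Let $Y$ be a scheme over $\cO_K$ and let
$$\bar\alpha\colon\Spec A/J\to Y$$
be a morphism of schemes such that $\bar\alpha^*\pi$ is nilpotent. The
ring $A$ is not assumed to be an $\cO_K$-algebra.

\begin{df}
For a test object $S_1$ over $S$, let ${\rm Lift}(\bar\alpha)(S_1)$ be
the set of pairs consisting of

{\rm (1)} an untilt $R_1^{\sharp+}=W(R_1^+)/(\xi_1)$ such that
$(\xi_1,[\varpi])=JW(R_1^+)$, and

{\rm (2)} a morphism of schemes $\alpha\colon\Spec R_1^{\sharp+}\to Y$
whose restriction to the spectrum of
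$R_1^{\sharp+}/\varpi^\sharp=W(R_1^+)/JW(R_1^+)$ is induced by
$\bar\alpha$.
\end{df}

\begin{pr}\label{prlift}
Assume that $Y$ is regular at every point of the image of
$\bar\alpha$. Then $S$ has a finite partition into open and closed
subsets over each of which ${\rm Lift}(\bar\alpha)$ is isomorphic to a
twisted ball. In particular, ${\rm Lift}(\bar\alpha)$ is a v-sheaf and
is acyclic over $S$.
\end{pr}

For the proof, we fix coordinates. Let $\cO$ be a Cohen ring of $k$.
By the structure theorem of Cohen, there is a surjection
$\cO[[t]]\to\cO_K$ sending $t$ to $\pi$. Hence an $\cO_K$-algebra of
finite type is a quotient of a regular ring
$$Q=\cO[[t]][T_1,\ldots,T_N].$$
Let $(x_i)_{i\in I}$ be the family formed by liftings of a $p$-basis
of $k$, by $t$ and by $T_1,\ldots,T_N$. The homomorphism
${\mathbf Z}[x_i;\,i\in I]\to Q$ is formally \'etale for the
$(p,t)$-adic topologies. This has two consequences.

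\smallskip
(Q1) Let $E$ be a ring, complete for a finitely generated ideal
${\mathfrak e}$, and let $\varphi\colon Q\to E/{\mathfrak e}$ be a
homomorphism sending $p$ and $t$ to nilpotent elements. Then the
liftings $Q\to E$ of $\varphi$ correspond bijectively to the families
of liftings of the $\varphi(x_i)$.

(Q2) For every $n$, the module $\Omega^1_Q\otimes_QQ/(p,t)^n$ is free
with basis $(dx_i)$. We write $df=\sum_i\partial_if\,dx_i$ in this
module. The sum is finite.
\smallskip

The next lemma is a form of the regularity criterion by
Frobenius--Witt differentials \cite{Sa3}.

\begin{lm}\label{lmreg}
Let $\kappa$ be a perfect field of characteristic $p$ and let
$\varphi\colon Q\to W(\kappa)$ be a homomorphism. Assume that the
kernel ${\mathfrak q}$ of $Q\to\kappa$ contains $t$. Then the
$\kappa$-linear map
$${\mathfrak q}/{\mathfrak q}^2\otimes_Q\kappa\to
pW(\kappa)/p^2W(\kappa)\oplus(\Omega^1_Q\otimes_Q\kappa),
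\qquad f\mapsto(\varphi(f),df)$$
is injective.
\end{lm}

\begin{proof}
The residue field of ${\mathfrak q}$ is formally smooth over
${\mathbf F}_p$. Hence the conormal sequence of the local
${\mathbf F}_p$-algebra $Q_{\mathfrak q}/p$ is exact on the left. The
kernel of the second component is therefore spanned by $p\otimes1$.
The first component does not vanish on $p\otimes1$.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prlift}}]
The specialization map $S\to\Spec A/J$ is continuous and surjective.
After a partition of $S$, we may thus assume that $\bar\alpha$ factors
through an affine open subscheme of $Y$. Since $R_1^{\sharp+}$ is
$\varpi^\sharp$-adically complete, so does every lifting. Hence we may
assume that $Y=\Spec Q/{\mathfrak a}$. By (Q1), we lift
$\bar\alpha^*\colon Q\to A/J$ to a homomorphism
$\varphi\colon Q\to A$.

Let $z\in S$, and let ${\mathfrak q}\supset{\mathfrak a}$ be the
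kernel of $Q\to A\to\kappa(z)$. Since $Q_{\mathfrak q}$ and
$Q_{\mathfrak q}/{\mathfrak a}Q_{\mathfrak q}$ are regular, there are
$f_1,\ldots,f_c\in{\mathfrak a}$ forming a part of a regular system of
parameters of $Q_{\mathfrak q}$, and $g\in Q\smallsetminus{\mathfrak q}$
such that $g{\mathfrak a}\subset(f_1,\ldots,f_c)$. Since
$\varphi(f_n)\in J$, we can write
$$\varphi(f_n)=a_n\xi+b_n[\varpi]\qquad(a_n,b_n\in A,\ n=1,\ldots,c).$$
We apply Lemma \ref{lmreg} to the composition of $\varphi$ with
(\ref{eqWz}). It shows that the $c$ rows
\begin{equation}
\bigl(a_n,\ (\partial_if_n)_{i\in I}\bigr)\qquad(n=1,\ldots,c),
\label{eqrows}
\end{equation}
with entries in $A/J$, become linearly independent over $\kappa(z)$.
Choose a minor $\delta$ of size $c$ which does not vanish in
$\kappa(z)$. The non-vanishing of $\delta\cdot\bar\alpha^*g$ is an
open condition on $z$. After a further partition of $S$, we may
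therefore assume that $\delta$ and $\bar\alpha^*g$ are units of $A/J$.

Take variables $u$ and $y=(y_i)_{i\in I}$. By (Q1), there is a unique
lifting $\psi\colon Q\to A\langle y\rangle$ of $\bar\alpha^*$ such that
$\psi(x_i)=\varphi(x_i)+[\varpi]y_i$. The difference $\psi-\varphi$
induces a derivation
$Q\to JA\langle y\rangle/J^2A\langle y\rangle$. By (Q2), we obtain
$$\psi(f_n)\equiv a_n\xi+b_n[\varpi]+[\varpi]\sum_i\partial_if_n\cdot y_i
\quad\bmod J^2A\langle y\rangle.$$
Modulo $\xi-[\varpi]u$, the ideal $JA\langle u,y\rangle$ is generated
by $[\varpi]$. Hence there are elements
$\Phi_n\in A\langle u,y\rangle$ such that
\begin{align}
\psi(f_n)&\equiv[\varpi]\,\Phi_n&&\bmod\ \xi-[\varpi]u,\label{eqPhi1}\\
\Phi_n&\equiv b_n+a_nu+\sum_i\partial_if_n\cdot y_i&&\bmod\ J.\label{eqPhi2}
\end{align}

We describe the $S_1$-points of ${\rm Lift}(\bar\alpha)$. By
(\ref{eqxi}) applied to $\xi-[\varpi]u$, an untilt satisfies the
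condition (1) if and only if $\xi=\varpi^\sharp u$ in $R_1^{\sharp+}$
for some $u\in R_1^{\sharp+}$. This $u$ is unique. By (Q1), the
homomorphisms $Q\to R_1^{\sharp+}$ lifting $\bar\alpha^*$ are the
specializations of $\psi$, and they correspond bijectively to the
elements $y\in(R_1^{\sharp+})^I$. Such a homomorphism sends $g$ to a
unit, so it kills ${\mathfrak a}$ if and only if it kills the $f_n$.
By (\ref{eqPhi1}), and since $\varpi^\sharp$ is a non-zero divisor,
this means $\Phi_n(u,y)=0$. Thus ${\rm Lift}(\bar\alpha)(S_1)$ is the
set of untilts together with a solution $(u,y)$ in $R_1^{\sharp+}$ of
$$\xi-[\varpi]u=0,\qquad\Phi_1=\cdots=\Phi_c=0.$$

Let $w$ be the family obtained from $(u,y)$ by removing the $c$
variables which correspond to the columns of $\delta$. Consider the
endomorphism of the $A$-algebra $A\langle u,y\rangle$ which fixes $w$
and sends these $c$ variables to $\Phi_1,\ldots,\Phi_c$. By
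(\ref{eqrows}) and (\ref{eqPhi2}), it is an affine automorphism modulo
$J$. It is then an automorphism of the graded ring
$({\rm gr}_JA)[u,y]$, and hence of $A\langle u,y\rangle$. Therefore
$A\langle u,y\rangle/(\Phi_1,\ldots,\Phi_c)=A\langle w\rangle$. If
$\eta\in A\langle w\rangle$ denotes the image of $\xi-[\varpi]u$, we
obtain ${\rm Lift}(\bar\alpha)=B_\eta$. The last assertion follows
from Proposition \ref{prball}.
\end{proof}

\section{Tubes and the ramification filtration}

\subsection{Congruences}\label{sscong}

Let $m\geqq r$ be an integer. Let $K'$ be a second complete discrete
valuation field, with an isomorphism
\begin{equation}
\cO_K/\pi^m\simeq\cO_{K'}/\pi'^m.
\label{eqclose}
\end{equation}
Since $m\geqq2$, we may choose the uniformizer $\pi'$ so that it
corresponds to $\pi$. Let $X$ be a scheme of finite type over the ring
(\ref{eqclose}). Let $X\to Y$ and $X\to Y'$ be closed immersions over
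$\cO_K$ and over $\cO_{K'}$ respectively.

Let $S=\Spa(R,R^+)$ be a test object. Since open coverings of $S$
split, an $S$-point of $(Y^\rig)^\dia$ is an untilt
$R^{\sharp+}=W(R^+)/(\xi)$ together with a morphism of schemes
$\alpha\colon\Spec R^{\sharp+}\to Y$ such that $\alpha^*\pi$ is a
pseudo-uniformizer. Since \'etale coverings of $S$ split and $R$ is
perfect, we can write $\alpha^*\pi=(\pi^\flat)^\sharp$, and we can
choose $\varpi=(\pi^\flat)^r\in R^+$. Up to a unit of $R^+$, the
element $\varpi$ does not depend on the choices. The point lies in the
tube $X^r_Y$ if and only if $\alpha$ modulo $\varpi^\sharp$ factors
through $X$. In this case, we call
$$J=(\xi,[\varpi])\subset W(R^+),\qquad
\bar\alpha\colon\Spec W(R^+)/J\to X$$
the {\em truncation} of the point. Its formation commutes with
pull-back.

\begin{df}
We define $Z(Y,Y')\subset(X^r_Y)^\dia\times(X^r_{Y'})^\dia$ to consist
of the pairs of points with the same truncation. In the case where
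$Y=\Spec\cO_K$, $Y'=\Spec\cO_{K'}$ and $X=\Spec\cO_K/\pi^m$, we denote
it by $\cR$, and we denote the projections by
$$\begin{CD}\Spd K@<{p_1}<<\cR@>{p_2}>>\Spd K'.\end{CD}$$
\end{df}

The two points of a pair are in general defined on different untilts.
The structure morphisms of $Y$ and $Y'$ induce a morphism
$Z(Y,Y')\to\cR$.

\begin{pr}\label{prZ}
Assume that $Y'$ is regular at every point of $X$.

{\rm 1.} The presheaf $Z(Y,Y')$ is a v-sheaf, and the projection
$Z(Y,Y')\to(X^r_Y)^\dia$ is acyclic. In particular, $p_1$ and $p_2$
are acyclic.

{\rm 2.} If $Y$ is smooth over $\cO_K$, then the morphism
$$Z(Y,Y')\to\cR\times_{p_2,\Spd K'}(X^r_{Y'})^\dia$$
is acyclic.
\end{pr}

\begin{proof}
1. Fix an $S$-point of $(X^r_Y)^\dia$, with $\pi^\flat$, $\varpi$ and
$(J,\bar\alpha)$ as above. We regard $\bar\alpha$ as a morphism to
$Y'$, and we show that the fiber of $Z(Y,Y')$ over this point is
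${\rm Lift}(\bar\alpha)$. After changing $S$, it suffices to compare
the $S$-points.

Let $(\xi',\alpha')$ be a point of $(X^r_{Y'})^\dia$ with truncation
$(J,\bar\alpha)$, so that $J=(\xi',[\varpi'])$ for the corresponding
$\varpi'$. Reducing the equality $(\xi,[\varpi])=(\xi',[\varpi'])$
modulo $\xi'$ and modulo $\xi$, we obtain $|\varpi|=|\varpi'|$ at
every point of $S$. Hence $J=(\xi',[\varpi])$, and the point belongs
to ${\rm Lift}(\bar\alpha)$.

Conversely, let $(\xi',\alpha')$ be a point of
${\rm Lift}(\bar\alpha)$. The element
$\bar\alpha^*\pi'=\bar\alpha^*\pi$ is the class of $[\pi^\flat]$.
Hence $\alpha'^*\pi'\equiv[\pi^\flat]$ modulo $[\varpi]$ in
$W(R^+)/(\xi')$. Since $r>1$, the element $\alpha'^*\pi'$ is a unit
multiple of the image of $[\pi^\flat]$. Thus $(\xi',\alpha')$ is a
point of $(X^r_{Y'})^\dia$ with truncation $(J,\bar\alpha)$.

By Proposition \ref{prlift} for the field $K'$, the fibers are
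v-sheaves and are acyclic. This proves the assertions on $Z(Y,Y')$ and
on $p_1$. The assertion on $p_2$ follows by symmetry.

2. An $S$-point of the target consists of an untilt $R^\sharp$ over
$K$ and of a point $(\xi',\alpha')$ of $(X^r_{Y'})^\dia$, such that
$\bar\alpha'$ is a morphism
$\Spec R^{\sharp+}/\varpi^\sharp\to X\subset Y$ over $\cO_K$. The
fiber classifies the liftings of $\bar\alpha'$ to $Y$ over $\cO_K$, on
the {\em fixed} untilt. After a partition of $S$, we may assume that
$Y$ is affine and \'etale over an affine space. Then the liftings
correspond to the liftings of the coordinates, and they form a ball of
radius $|\varpi^\sharp|$ over $R^\sharp$. We conclude by Lemma
\ref{lmac}.2.
\end{proof}

\subsection{Cohomology of a tube}\label{ssmain}

In this subsection, we take $K'=K$ and the identity in
(\ref{eqclose}). Then $\cR$ does not depend on $m$, and it contains
the diagonal. We define a functor and, by restriction to the diagonal,
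a morphism of functors
$$T=Rp_{1*}p_2^*\colon D^+(G,\Lambda)\to D^+(G,\Lambda),
\qquad\varepsilon\colon T\to{\rm id}.$$
Let ${\mathbf B}=\cR\times_{p_1,\Spd K}\Spd C$. Let
$b\colon\Spd C\to{\mathbf B}$ be the diagonal point and let
$\rho\colon{\mathbf B}\to\Spd K$ be induced by $p_2$. By (D1), if we
forget the action of $G$, the morphism $\varepsilon\colon T(N)\to N$
becomes
\begin{equation}
b^*\colon R\Gamma({\mathbf B},\rho^*N)\to N.
\label{eqb}
\end{equation}
By Proposition \ref{prZ}.1, the morphism ${\mathbf B}\to\Spd C$ is
acyclic. In particular, ${\mathbf B}$ is connected.

\begin{lm}\label{lmT}
Let $P$ be a smooth scheme over $\cO_K$ and let $X\subset Y\subset P$
be closed subschemes. Assume that $Y$ is regular at every point of the
closed fiber of $X$. Let
$${\rm res}\colon M=R\Gamma(X^r_{P,C},\Lambda)\to
N=R\Gamma(X^r_{Y,C},\Lambda)$$
be the restriction morphism in $D^+(G,\Lambda)$. Then
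$\varepsilon\colon T(M)\to M$ and $T({\rm res})\colon T(M)\to T(N)$
are isomorphisms.
\end{lm}

\begin{proof}
We may replace $X$ by $X_m$. We consider the commutative diagram
$$\begin{CD}
Z(P,Y)@>>>\cR\times_{p_2,\Spd K}(X^r_Y)^\dia@>>>(X^r_Y)^\dia\\
@VVV@VVV@VVV\\
(X^r_P)^\dia@.\cR@>{p_2}>>\Spd K\\
@VVV@VV{p_1}V\\
\Spd K@=\Spd K.
\end{CD}$$
Let $h_Y\colon Z(P,Y)\to\Spd K$ be the composition of the left column.
The two arrows starting from $Z(P,Y)$ are acyclic by Proposition
\ref{prZ}. Applying (D1) to the cartesian square on the right, we
obtain isomorphisms
\begin{equation}
M\longrightarrow Rh_{Y*}\Lambda\longleftarrow T(N).
\label{eqMN}
\end{equation}
This holds also for $Y=P$, and the inclusion $Z(P,Y)\subset Z(P,P)$
gives a commutative diagram
$$\begin{CD}
M@>{\sim}>>Rh_{P*}\Lambda@<{\sim}<<T(M)\\
@|@VVV@VV{T({\rm res})}V\\
M@>{\sim}>>Rh_{Y*}\Lambda@<{\sim}<<T(N).
\end{CD}$$
Hence $T({\rm res})$ is an isomorphism.

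The diagonal $s\colon(X^r_P)^\dia\to Z(P,P)$ is a section of the first
projection. Thus $s^*\colon Rh_{P*}\Lambda\to M$ is the inverse of the
first arrow in (\ref{eqMN}) for $Y=P$. The composition of $s$ with the
morphism to $\cR\times_{p_2,\Spd K}(X^r_P)^\dia$ is the base change of
the diagonal of $\cR$. Hence $\varepsilon$ is the composition of the
isomorphisms $T(M)\to Rh_{P*}\Lambda\to M$.
\end{proof}

We next show that the monodromy group of
$\rho\colon{\mathbf B}\to\Spd K$ is $G^r$.

\begin{lm}\label{lmmon}
Let $V$ be a discrete $\Lambda[G]$-module.

{\rm 1.} The map $b^*\colon H^0({\mathbf B},\rho^*V)\to V$ is an
injection with image $V^{G^r}$.

{\rm 2.} If $G^r$ acts trivially on $V$, then $\rho^*V$ is constant
and $\varepsilon\colon T(V)\to V$ is an isomorphism.
\end{lm}

\begin{proof}
Let $L\subset\bar K$ be a finite Galois extension with group $\Gamma$.
Since ${\mathbf B}$ is connected, $\Gamma$ permutes transitively the
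connected components of the $\Gamma$-torsor
${\mathbf B}\times_{\rho,\Spd K}\Spd L$. Let $H\subset\Gamma$ be the
stabilizer of the component containing the lifting of $b$ defined by
$L\subset C$. For a $\Lambda[\Gamma]$-module $V$, the map $b^*$
identifies $H^0({\mathbf B},\rho^*V)$ with $V^H$, and $\rho^*V$ is
constant if $V=V^H$.

We apply Lemma \ref{lmT} to $X=Y=\Spec\cO_L$, embedded in an affine
space $P$. Then $N$ is the regular representation of $\Gamma$. Since
$\varepsilon\circ T({\rm res})={\rm res}\circ\varepsilon$, the image
$N^H$ of $H^0(T(N))\to N$ equals the image of $H^0(M)\to N$. The
latter is $N^{G^r}$ by (R2). Hence $H$ is the image of $G^r$ in
$\Gamma$.

A general $V$ is the union of its invariants under the groups
${\rm Gal}(\bar K/L)$, and ${\mathbf B}$ is quasi-compact. This proves
1 and the constancy in 2. The rest of 2 follows from (\ref{eqb}) and
the acyclicity of ${\mathbf B}$.
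\end{proof}

\begin{thm}\label{thmtube}
Let $K$ be a complete discrete valuation field of residue
characteristic $p>0$ and let $r>1$ be a rational number. Let $P$ be a
smooth scheme over $\cO_K$ and let $X\subset P$ be a closed subscheme.

{\rm 1.} The group $G^r$ acts trivially on $\bH^q(X^r_P)$ for every
$q$.

{\rm 2.} Let $Y\subset P$ be a closed subscheme which contains $X$ and
is regular at every point of the closed fiber of $X$. Then restriction
induces an isomorphism
$$\bH^q(X^r_P)\to\bH^q(X^r_Y)^{G^r}$$
for every $q$.

{\rm 3.} If $X$ is regular, then restriction induces an isomorphism
$\bH^q(X^r_P)\to H^q(X_{\bar k},R\Psi\Lambda)^{G^r}$. If moreover $X$
is proper, then it induces an isomorphism
\begin{equation}
H^q(X^r_{P,C},\Lambda)\longrightarrow H^q(X_{\bar K},\Lambda)^{G^r}.
\label{eqmain}
\end{equation}
\end{thm}

\begin{proof}
We use the notation of Lemma \ref{lmT}.

1. By Lemma \ref{lmT} for $Y=P$, the map
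$b^*\colon H^q({\mathbf B},\rho^*M)\to H^q(M)$ is surjective. It
factors through $H^0({\mathbf B},\rho^*H^q(M))$. Hence
$H^q(M)=H^q(M)^{G^r}$ by Lemma \ref{lmmon}.1.

2. By 1, we have $M^-=0$ in (\ref{eqdec}). Thus ${\rm res}$ factors as
$$M\overset{a}\longrightarrow N^{G^r}\subset N^{G^r}\oplus N^-=N.$$
The morphism $T({\rm res})\colon T(M)\to T(N^{G^r})\oplus T(N^-)$ is
an isomorphism by Lemma \ref{lmT}, and its second component is $0$.
Therefore $T(N^-)=0$ and $T(a)$ is an isomorphism. By Lemma
\ref{lmmon}.2 applied to the cohomology modules, $\varepsilon$ is an
isomorphism for the bounded below complexes $M$ and $N^{G^r}$. Hence
$a$ is an isomorphism.

3. This is the case $Y=X$ of 2.
\end{proof}

\begin{cor}\label{corAS}
Let $L$ be a finite separable extension of $K$ and embed
$X=\Spec\cO_L$ in a smooth scheme $P$. Then every connected component
of $X^r_{P,C}$ has the cohomology of a point, for every $r>1$.
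\end{cor}

\begin{proof}
The right hand side of (\ref{eqmain}) vanishes for $q>0$.
\end{proof}

If $\cO_L$ is generated by one element and $P={\mathbf A}^1$, the
components are discs. The corollary holds without this assumption.

\begin{ex}
{\rm The regularity in Theorem \ref{thmtube}.3 cannot be dropped. For
$X=\Spec\cO_K[x]/(x(x-\pi^n))$, the group $G$ acts trivially on
$H^0(X_{\bar K},\Lambda)=\Lambda^2$, while the tube in ${\mathbf A}^1$
is a disc for $r\leqq2n$.}
\end{ex}

\subsection{Conductor of the direct image}\label{sscond}

For proper regular $X$, the groups in (\ref{eqmain}) are finite, and
the isomorphisms are compatible with change of $\Lambda$. By passing
to the limit, we may also take $\Lambda={\mathbf Z}_\ell$ or
${\mathbf Q}_\ell$ for a prime $\ell\neq p$.

Let $V$ be a continuous representation of $G$ of finite dimension over
a finite field of characteristic $\ell$ or over ${\mathbf Q}_\ell$.
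The wild inertia group acts through a finite quotient. The slope
decomposition $V=\bigoplus_{s\geqq1}V^{(s)}$ is characterized by
$V^{G^r}=\bigoplus_{s<r}V^{(s)}$ for $r>1$; see
\cite[Theorem 3.8]{AS}. The total dimension is
$\dim{\rm tot}\,V=\sum_ss\cdot\dim V^{(s)}$. If $k$ is perfect, it
equals $\dim V+{\rm Sw}\,V$.

\begin{cor}\label{corcond}
Let $X$ be a regular proper scheme over $\cO_K$, embedded in a smooth
scheme $P$. Let $\Lambda$ be a finite field of characteristic
$\ell\neq p$ or ${\mathbf Q}_\ell$. Put
$$b_q=\dim H^q(X_{\bar K},\Lambda),\qquad
b_q(r)=\dim H^q(X^r_{P,C},\Lambda).$$
Then $b_q(r)$ is the number of slopes $<r$ of
$H^q(X_{\bar K},\Lambda)$, counted with multiplicities. In particular,
it is a non-decreasing step function of $r$, equal to $b_q$ for large
$r$, and we have
$$\dim{\rm tot}\,H^q(X_{\bar K},\Lambda)
=b_q+\int_1^\infty\bigl(b_q-b_q(r)\bigr)\,dr.$$
If $k$ is perfect, we have
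\begin{equation}
{\rm Sw}\,H^q(X_{\bar K},\Lambda)=
\int_1^\infty\bigl(b_q-b_q(r)\bigr)\,dr.
\label{eqsw}
\end{equation}
\end{cor}

\begin{proof}
The first assertion follows from (\ref{eqmain}). A slope $s$
contributes $s-1$ to the integral.
\end{proof}

Let $f\colon{\mathcal X}\to{\mathcal Y}$ be a projective morphism of
regular excellent schemes, for instance of smooth schemes over a field
as in \cite{Sa}. Let $\zeta\in{\mathcal Y}$ be a point of codimension
$1$ and of residue characteristic $p$. The base change of
${\mathcal X}$ to the completed local ring at $\zeta$ is regular.
Hence Corollary \ref{corcond} gives all the slopes of each sheaf
$R^qf_*\Lambda$ at $\zeta$. No condition on the critical locus of $f$
is needed.

The theorem also determines the ramification filtration for a variety
which is not known to have a regular model. Let $U$ be a connected
proper smooth scheme over $K$. By \cite[Theorem 6.5]{dJ}, there are a
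regular projective scheme $X\subset P={\mathbf P}^N_{\cO_K}$ and an
alteration $X_K\to U$. The pull-back is injective on cohomology with
coefficients in ${\mathbf Q}_\ell$. Thus a class in
$H^q(U_{\bar K},{\mathbf Q}_\ell)$ is fixed by $G^r$ if and only if
its pull-back extends to $X^r_{P,C}$.

\subsection{Close fields}\label{ssclose}

We return to a general isomorphism (\ref{eqclose}) and to a finite
ring $\Lambda$. We mark the objects attached to $K'$ with a prime. By
Proposition \ref{prZ}.1, the sheaf $\cR$ is connected. We choose a
geometric point of $\cR$ together with liftings of its projections to
$\Spd C$ and to $\Spd C'$. Let $\Pi$ be the fundamental group
classifying the finite \'etale coverings of $\cR$, with this base
point. The projections induce homomorphisms $\Pi\to G$ and $\Pi\to G'$.

\begin{lm}\label{lmPi}
The homomorphisms $\Pi\to G/G^r$ and $\Pi\to G'/G'^r$ are surjective
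and have the same kernel. The resulting isomorphism
\begin{equation}
G/G^r\simeq G'/G'^r
\label{eqGG}
\end{equation}
is compatible with the surjections to the absolute Galois group of
$k$.
\end{lm}

\begin{proof}
By Lemma \ref{lmac}.1, we have $H^0(\cR,p_1^*V)=V^G$ for every finite
$\Lambda[G]$-module $V$. Hence $\Pi\to G$ is surjective, and so is
$\Pi\to G'$.

Let $(\beta,\beta')$ be a geometric point of $\cR$. The fiber of $p_1$
over $\beta$ consists of the points of $\Spd K'$ with the same
truncation as $\beta'$. It is therefore a base change of the space
${\mathbf B}'$ of Subsection \ref{ssmain}, compatibly with the
morphisms to $\Spd K'$. Similarly, the fiber of $p_2$ over $\beta'$ is
a base change of ${\mathbf B}$.

Let $V'$ be a finite $\Lambda[G'/G'^r]$-module. By Lemma
\ref{lmmon}.2, the sheaf $p_2^*V'$ is constant on the geometric fibers
of $p_1$. Put $V=p_{1*}p_2^*V'$. By (D1) and the acyclicity of $p_1$,
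the morphism $p_1^*V\to p_2^*V'$ is an isomorphism. Then $p_1^*V$ is
constant on the geometric fibers of $p_2$. By (D1) and Lemma
\ref{lmmon}.1, this implies $V=V^{G^r}$. Thus the kernel of
$\Pi\to G/G^r$ acts trivially on every $V'$, and so it is contained in
the kernel of $\Pi\to G'/G'^r$. The other inclusion follows by
symmetry.

Consider the unramified extensions of $K$ and of $K'$ with a given
residue field. By Hensel's lemma, their pull-backs to $\cR$ both
classify the liftings of the truncation to the same finite \'etale
covering of $\Spec\cO_K/\pi^m$. This gives the last assertion.
\end{proof}

\begin{thm}\label{thmclose}
Let $X\to Y$ and $X\to Y'$ be as in Subsection {\rm\ref{sscong}}, and
assume that $Y$ and $Y'$ are regular at every point of $X$. Then, for
$1<r\leqq m$, there are isomorphisms
$$\bH^q(X^r_Y)^{G^r}\simeq\bH^q(X^r_{Y'})^{G'^r}$$
which are equivariant for {\rm(\ref{eqGG})} and functorial in
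$(X,Y,Y')$ and in $\Lambda$.

In particular, let $Y$ and $Y'$ be regular proper schemes over $\cO_K$
and over $\cO_{K'}$, and let $m\geqq2$. Then an isomorphism
$Y_m\simeq Y'_m$ compatible with {\rm(\ref{eqclose})} induces
equivariant isomorphisms
\begin{equation}
H^q(Y_{\bar K},\Lambda)^{G^m}\simeq H^q(Y'_{\bar K'},\Lambda)^{G'^m}.
\label{eqYY}
\end{equation}
\end{thm}

\begin{proof}
Let $V$ and $V'$ be the modules of locally constant $\Lambda$-valued
functions on $G/G^r$ and on $G'/G'^r$. By Lemma \ref{lmPi}, we have an
isomorphism $p_1^*V\simeq p_2^*V'$ compatible with the actions of the
group (\ref{eqGG}) by translation on the other side. Both projections
from $Z(Y,Y')$ are acyclic by Proposition \ref{prZ}.1. By Lemma
\ref{lmac}.1, we obtain equivariant isomorphisms
$$H^q(X^r_Y,V)\to H^q(Z(Y,Y'),p_1^*V)\simeq
H^q(Z(Y,Y'),p_2^*V')\gets H^q(X^r_{Y'},V').$$
The first group is the colimit of $H^q(X^r_{Y,L},\Lambda)$ over the
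finite Galois extensions $L$ of $K$ fixed by $G^r$. By (R1) and the
Hochschild--Serre spectral sequence, it equals $\bH^q(X^r_Y)^{G^r}$.
The last group is computed in the same way. For (\ref{eqYY}), we take
$X=Y_m$ and $r=m$, so that $X^r_Y=Y^\rig$ and $X^r_{Y'}=Y'^\rig$.
\end{proof}

\begin{cor}
Assume that $k$ is finite, and let $Y$ be a regular proper scheme over
$\cO_K$. For each $q$ and $\ell\neq p$, the Euler factor
$$\det\bigl(1-{\rm Frob}\cdot t:\
H^q(Y_{\bar K},{\mathbf Q}_\ell)^{I_K}\bigr),$$
where $I_K$ is the inertia group, depends only on the scheme $Y_2$
over the ring $\cO_K/\pi^2$.
\end{cor}

\begin{proof}
We have $G^2\subset I_K$. We take the limit of (\ref{eqYY}) for $m=2$
and $\Lambda={\mathbf Z}/\ell^n$, and we apply the last assertion of
Lemma \ref{lmPi}.
\end{proof}

\subsection{A bound for the slopes}\label{ssbound}

Let $X$ be a flat scheme over $\cO_K$ which is locally of complete
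intersection and has a smooth generic fiber. We do not assume that $X$
is regular. For an integer $j\geqq0$, let $Z_j$ be the support of
$\pi^j\cdot{\mathcal E}xt^1(\Omega^1_{X/\cO_K},\cO_X)$. It is a closed
subset of the closed fiber. Put $e=v(p)$, so that $e=\infty$ if $K$
has characteristic $p$. We assume that $\Lambda$ is a finite field.

\begin{pr}\label{prbound}
Let $r>1$ be a rational number such that
\begin{equation}
r>j+\frac{\min(j,e)}{p-1}.
\label{eqbound}
\end{equation}

{\rm 1.} The group $G^r$ acts trivially on the sheaves
$R^q\Psi\Lambda$ outside $Z_j$.

{\rm 2.} Assume that $X$ is proper and that $X_K$ has pure dimension
$d$. Then $G^r$ acts trivially on $H^q(X_{\bar K},\Lambda)$ if
$|q-d|>\dim Z_j$. If $Z_j$ is empty, it acts trivially for every $q$.
\end{pr}

\begin{proof}
1. We construct a retraction of the tube by integrating vector fields,
in the spirit of \cite[Proposition 1.7]{Fo}. The assumptions are
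\'etale local on $X$. Hence it suffices to show that $G^r$ acts
trivially on $\bH^q(X^\rig)$ in the following situation: $X$ is
defined in a smooth affine scheme $P=\Spec B$ by an ideal
${\mathfrak a}=(f_1,\ldots,f_c)$, and there are $\cO_K$-derivations
$D_1,\ldots,D_c$ of $B$ such that $D_if_n\equiv\pi^j\delta_{in}$
modulo ${\mathfrak a}$. The ideal ${\mathfrak a}+\pi^jB$ is stable
under the $D_i$.

Choose a finite extension $K_1$ of $K$, with uniformizer $\mu$, which
contains an element $\lambda$ of valuation $r-j>0$. Let $B_1$ be the
$\pi$-adic completion of $B\otimes\cO_{K_1}[t_1,\ldots,t_c]$ and put
$D=\sum_it_iD_i$. We define a homomorphism $h\colon B\to B_1$ over
$\cO_K$ which is congruent to the canonical one modulo
$(t)=(t_1,\ldots,t_c)$ and satisfies
\begin{equation}
h(f_n)\equiv f_n+\lambda\pi^jt_n
\quad\bmod\ \mu\cdot({\mathfrak a},\lambda\pi^j)B_1.
\label{eqh}
\end{equation}
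If $v(\lambda)>e/(p-1)$, we put $h=\sum_{s\geqq0}\lambda^sD^s/s!$. The
series converges, and $v(\lambda^s/s!)>v(\lambda)$ for $s\geqq2$.
Since $D^sf_n\in({\mathfrak a},\pi^j)B_1$, we obtain (\ref{eqh}).
Otherwise, we have $v(\lambda)>j/(p-1)$ by (\ref{eqbound}), and hence
$v(\lambda^p)>v(\lambda\pi^j)$. The sum $\sum_{s<p}\lambda^sD^s/s!$
defines a homomorphism $B\to B_1/\lambda^p(t)$. Since $B$ is smooth,
it lifts to a homomorphism $h\colon B\to B_1$, and (\ref{eqh}) holds
again.

Let $E$ be the ring of power-bounded functions on the smooth affinoid
$X^r_{P,K_1}$. We have $f_n=\lambda\pi^ju_n$ with $u_n\in E$. By
(\ref{eqh}), there are $g_n\in E\langle t\rangle$ such that
$$h(f_n)=\lambda\pi^j\bigl(u_n+t_n+\mu\,g_n(t)\bigr).$$
By successive approximation, the equations $h(f_n)=0$ have a unique
solution $t\in E^c$. Evaluating $h$ at this solution, we obtain a
homomorphism $B/{\mathfrak a}\to E$, and hence a morphism
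$X^r_{P,K_1}\to X^\rig_{K_1}$. On $X^\rig_{K_1}$, the unique solution
is $t=0$. Thus this morphism is a retraction, and
$\bH^q(X^r_P)\to\bH^q(X^\rig)$ is surjective. We conclude by Theorem
\ref{thmtube}.1.

2. The complex $R\Psi\Lambda[d]$ is perverse
\cite[Corollaire 4.5]{Il}. By (R1), it is the direct sum of its
$G^r$-invariant part and of a perverse sheaf which, by 1, is supported
on $Z_j$. The cohomology of the latter vanishes in the degrees $i$
with $|i|>\dim Z_j$ \cite[4.2.4]{BBD}.
\end{proof}

\begin{ex}
{\rm The inequality (\ref{eqbound}) cannot be weakened. Let
$1\leqq j\leqq e$ and $X=\Spec\cO_K[x]/(x^p+\pi^jx+\pi)$. Then $X$ is
regular and $Z_j$ is empty. The differences of the roots have
valuation $j/(p-1)$. Hence the tube is connected for $r=j+j/(p-1)$,
and $G^r$ acts non-trivially on $H^0(X_{\bar K},\Lambda)$.

If $K$ has characteristic $0$, let
$X=\Spec\cO_K[x]/(x^{p^n}-1-\pi)$ with $n\geqq1$ and let $j=ne$. Again
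$X$ is regular and $Z_j$ is empty. For $r=j+e/(p-1)$, the tube contains
the disc $v(x-x_0)\geqq e/(p-1)$ around a root $x_0$, and this disc
contains $p$ roots. Hence $G^r$ acts non-trivially on
$H^0(X_{\bar K},\Lambda)$.}
\end{ex}

\end{document}
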